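\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}^2}
\newcommand{\Ng}{{\mathcal N}}
\newcommand{\Eg}{{\mathcal E}}
\newcommand{\Bg}{{\mathcal B}}
\newcommand{\Kg}{{\mathcal K}}
\newcommand{\Ig}{{\mathcal I}}
\newcommand{\Rg}{{\mathcal R}}
\newcommand{\Wg}{{\mathcal W}}
\newcommand{\Og}{{\mathcal O}}
\newcommand{\A}{{\mathsf A}}
\newcommand{\lam}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\f}{\phi}
\newcommand{\w}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ax}{{\la x\ra}}
\newcommand{\les}{\lesssim}
\newcommand{\one}{{\bf 1}}

\title{Wave operators for Schr\"odinger operators with threshold
singularities and scaling-critical potentials in three dimensions}
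\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
We determine all $1\leq p\leq\infty$ for which the wave operators for
$H=-\Delta+V$ are bounded in $L^p(\R^3)$, for every type of threshold
behavior, when $V$ belongs to a scaling and translation invariant class
which contains all real potentials with $|V(x)|\leq C\ax^{-2-\ep}$.
The decay required so far was $\ax^{-7-\ep}$ in the presence of threshold
singularities and $\ax^{-5/2-\ep}$ in their absence. We also show that
the result is false for potentials of order $\ax^{-2}$ and for potentials
in the Lorentz space $L^{3/2,1}$.
\end{abstract}

\section{Introduction}

Let $H_0=-\Delta$ and $H=H_0+V$ in $L^2=L^2(\R^3)$, where $V$ is a real
function in the Lorentz space $L^{3/2,1}$. The wave operators
\begin{equation}\label{defw}
W_\pm=\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}
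\end{equation}
exist as strong limits and map $L^2$ isometrically onto the absolutely
continuous subspace for $H$ (\cite{IS}). Since
$f(H)P_{ac}(H)=W_\pm f(H_0)W_\pm^\ast$, estimates for functions of $H_0$
pass to functions of $H$ once $W_\pm$ are known to be bounded in the
relevant spaces $L^p$. By this we mean
$\|W_\pm u\|_p\leq C\|u\|_p$ for $u\in L^2\cap L^p$.

The admissible $p$ depend on the zero energy states. We write
$\la f,g\ra=\int fg\,dx$, $\ax=(1+|x|^2)^{1/2}$ and define
\[
\Ng=\{\f\in L^\infty\colon \f+(-\Delta)^{-1}V\f=0\},\quad
\Ng_k=\{\f\in\Ng\colon \ax^{k+1}\f\in L^\infty\}.
\]
By Lemma \ref{decay} below, $\Ng_0=\Ng$, the space $\Ng_1$ is the zero
energy eigenspace $\Eg=\Ng\cap L^2$, and $\f\in\Ng_k$ lies in $\Ng_{k+1}$
if and only if $\la V,Y\f\ra=0$ for all homogeneous harmonic polynomials
$Y$ of degree $k$. The elements of $\Ng\setminus\Eg$ are the resonances.
The following is known when $|V(x)|\leq C\ax^{-\delta}$.
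\begin{enumerate}
\item[(a)] Let $\Ng=\{0\}$. Then $W_\pm$ are bounded in $L^p$ for all
$1\leq p\leq\infty$ if $\delta>5$ (Yajima \cite{Y95}), and in fact if
$\ax^{\sigma}V\in L^2$ for some $\sigma>1$, which covers $\delta>5/2$
(Beceanu and Schlag \cite{BS}).
\item[(b)] Let $\Ng\neq\{0\}$ and $\delta>7$. Yajima proved that $W_\pm$
are bounded for $1<p<3$, for all $1<p<\infty$ if and only if $\Ng=\Ng_2$
(\cite{Ydoc}), for $p=1$ if and only if $\Ng=\Eg$, and for $p=\infty$ if
all moments of order at most two of $V\f$, $\f\in\Ng$, vanish
(\cite{Y16}). See \cite{GG,EGL} for higher dimensions.
\item[(c)] Let $\Ng=\Eg$ and $\delta>7$. Cheng, Miao and Yao \cite{CMY}
recently proved that $W_\pm$ are bounded in $L^\infty$ if and only if
$\Ng=\Ng_3$.
\end{enumerate}
The exponent suggested by the scaling $V\mapsto r^2V(rx)$ is $\delta=2$.
For $\Ng=\{0\}$, a structure formula for $W_\pm$ which implies the
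$L^p$ bounds was stated in \cite{Bec} for the critical space
$\dot B^{1/2}$, normed by
$\sum_{j\in{\mathbb Z}}2^{j/2}\|V\|_{L^2(|x|\sim2^j)}$. Its corrected
version \cite{BS}, however, needs the condition in (a). The case of
$\dot B^{1/2}$ is left open in \cite{BS2}, where small potentials are
treated under an additional scaling invariant condition.

In this paper we settle the problem of $L^p$ boundedness, with or without
threshold singularities, in the space $\Bg$ with the norm
\[
\|V\|_\Bg=\inf\Big\{\sum_j\rho_j^{1/2}\|v_j\|_2\colon
V=\sum_jv_j,\ \ {\rm diam}\,({\rm supp}\,v_j)\leq\rho_j\Big\}.
\]
This is a block space, familiar as a predual of a Morrey space. Its norm
is invariant under translations and the scaling above, $C_0^\infty$ is
dense in it, and $\dot B^{1/2}\subset\Bg\subset L^{3/2,1}$. In particular
$V\in\Bg$ if $\ax^\sigma V\in L^2$ for some $\sigma>1/2$, hence if
$|V(x)|\leq C\ax^{-2-\ep}$.

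\begin{theorem}\label{main}
Let $V\in\Bg$ be real. Then $W_\pm$ are bounded in $L^p$ exactly for the
following $p\in[1,\infty]$:
\begin{enumerate}
\item[\rm(1)] $1<p<3$, if $\Ng\neq\Eg$;
\item[\rm(2)] $1\leq p<3$, if $\Ng=\Eg\neq\Ng_2$;
\item[\rm(3)] $1\leq p<\infty$, if $\Ng=\Ng_2\neq\Ng_3$;
\item[\rm(4)] $1\leq p\leq\infty$, if $\Ng=\Ng_3$, in particular if
$\Ng=\{0\}$.
\end{enumerate}
\end{theorem}

The next theorem shows that the decay assumption is optimal.

\begin{theorem}\label{sharp}
{\rm(1)} Let $V$ be radial and $0\leq V\leq C\ax^{-1-\ep}$. If $W_\pm$
are bounded in $L^1$ and in $L^\infty$, then
$\int_0^\infty rV(r)dr<\infty$.

\noindent{\rm(2)} For every $1<p<2$ there is a smooth real
$V=O(\ax^{-2})$ for which $W_\pm$ are unbounded in $L^p$ or in $L^{p'}$,
$p'=p/(p-1)$.

\noindent{\rm(3)} There is a smooth $V\geq0$ in
$\bigcap_{q>1}L^q\subset L^{3/2,1}$ with $\Ng=\{0\}$ for which $W_\pm$
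are unbounded in $L^1$.
\end{theorem}

Thus, when $V$ in (1) is also decreasing, $V\in\Bg$ is necessary and
sufficient for the boundedness in all $L^p$. By (3), $\Bg$ cannot be
replaced by $L^{3/2,1}$ or by the global Kato class, although dispersive
estimates hold for such potentials (\cite{RS,BG}). We do not obtain the
structure formula of \cite{BS}, and we do not discuss whether local square
integrability can be relaxed.

The proof has two new ingredients. First, only the two outermost
scatterings in the Born expansion are estimated by the norm of $\Bg$,
through $L^2$ estimates for the wave equation. The others are controlled
in the Kato norm by the Wiener algebra method of Beceanu and Goldberg
\cite{BG,BG2}. Second, the threshold expansions of Jensen and Kato
\cite{JK}, which consume decay of $V$, are replaced by identities for
truncated zero energy states.

We write $X\les Y$ for $X\leq CY$, $|\nabla|=\sqrt{H_0}$,
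$\hat u(\xi)=\int e^{-ix\xi}u\,dx$ and $(f\otimes g)u=\la g,u\ra f$.
We fix an even real $\theta\in C_0^\infty((-2,2))$ equal to $1$ on
$[-1,1]$ and put $\theta_\mu(\lam)=\theta(\lam/\mu)$. The Kato norm is
\[
\|f\|_\Kg=\sup_x\int\frac{|f(y)|}{|x-y|}dy
\les\|f\|_{L^{3/2,1}}\les\|f\|_\Bg .
\]
Complex conjugation interchanges $W_+$ and $W_-$, so we consider only
$W=W_-$. Until Section \ref{examples}, $V\in\Bg$ is real.

\section{Preliminaries}

For $\lam\in\R$ let $G_0(\lam)$ be the operator with the kernel
$e^{i\lam|x-y|}/4\pi|x-y|$, and let
\[
E_0(\lam)=\frac{\lam}{\pi i}(G_0(\lam)-G_0(-\lam)),\quad\mbox{so that}\quad
\int_0^\infty a(\lam)E_0(\lam)d\lam=a(|\nabla|).
\]
We often omit the argument $\lam$. We use the following facts, valid for
all real $V\in L^{3/2,1}$ (\cite[Sections 3 and 4]{BS}). The operator
$G_0(\lam)V$ is compact in $L^\infty$, is norm continuous in $\lam$, has
continuous functions as values and is the transpose of $VG_0(\lam)$ in
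$L^1$. The inverse $(1+G_0(\lam)V)^{-1}$ exists for $\lam\neq0$ and is
uniformly bounded for large $|\lam|$; it exists for $\lam=0$ if and only
if $\Ng=\{0\}$. If $V$ is small, $W$ is unitary. Taking the Abel limit in
\eqref{defw} gives the usual stationary formula
\begin{equation}\label{stat}
Wu=\int_0^\infty(1+G_0(\lam)V)^{-1}E_0(\lam)u\,d\lam
=\frac1{(2\pi)^3}\int\psi(\cdot,\eta)\hat u(\eta)d\eta,
\end{equation}
where $\psi(\cdot,\eta)=(1+G_0(|\eta|)V)^{-1}e^{i\eta\,\cdot}$. Here
$\hat u\in L^1\cap L^2$, and $\hat u$ vanishes near $0$ unless
$\Ng=\{0\}$.

We fix a splitting $V=V_1+U$ with real $U\in C_0^\infty$ and
$\|V_1\|_\Bg$ so small that $\|V_1\|_\Kg\leq1$ and the wave operator
$W_1$ for $H_1=H_0+V_1$ is unitary. The Born series define
\[
G_1=(1+G_0V_1)^{-1}G_0=G_0(1+V_1G_0)^{-1},\quad E_1=(1+G_0V_1)^{-1}E_0,
\]
and the function $\psi_1$ which corresponds to $\psi$. If
$f\in L^1\cap\Kg$, then $w=(1+G_0V)^{-1}G_0f$ equals $G_1(f-Uw)$. Hence
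$Vw\in L^1$, and the inverses in $L^1$ and $L^\infty$ are related by
\begin{equation}\label{cons}
(1+VG_0)^{-1}f=f-V(1+G_0V)^{-1}G_0f .
\end{equation}

Let $\A$ be the Banach algebra of functions
$a(\lam)=\int e^{i\lam t}\check a(dt)$, normed by the total variation of
the measure $\check a$. We have $\|a'\|_\A=\int|t||\check a|(dt)$ and, by
considering $a=e^{i\lam t}$,
\begin{equation}\label{loc}
\|\theta_\delta(\cdot-\lam_0)(a-a(\lam_0))\|_\A
\les\int\min(1,\delta|t|)|\check a|(dt).
\end{equation}
For $X=L^q$ or $\Bg$, the norm of $f(\lam,x)$ in $X(\A)$ is the norm in
$X$ of $x\mapsto\|f(\cdot,x)\|_\A$. Note that $|f|\leq|g|$ implies
$\|f\|_\Bg\leq\|g\|_\Bg$.

The next lemma describes the zero energy states; see \cite{Bec2,Gra} for
related results with critical potentials.

\begin{lemma}\label{decay}
We have $\Ng=\Ng_0$. A function $\f\in\Ng_k$ belongs to $\Ng_{k+1}$ if and
only if $\la V,Y\f\ra=0$ for all homogeneous harmonic polynomials $Y$ of
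degree $k$. If it does not, then $\f\in L^q$ exactly for $q>3/(k+1)$.
\end{lemma}

\begin{proof}
Let $k\geq0$ and suppose that $\ax^k\f\in L^\infty$ and that the harmonic
moments of $V\f$ of degree less than $k$ vanish. With the Legendre
polynomials $P_n$ and $\hat x=x/|x|$, we then have
\[
-4\pi\f(x)=\int K(x,z)(V\f)(z)dz,\quad
K(x,z)=\frac1{|x-z|}-\sum_{n<k}\frac{|z|^nP_n(\hat x\cdot\hat z)}{|x|^{n+1}}.
\]
Considering $|z|\leq|x|/2$ and $|z|>|x|/2$ separately, we find
\begin{equation}\label{multi}
|K(x,z)|\les\frac{|z|^n}{|x|^n}\Big(\frac1{|z|}+\frac1{|x-z|}\Big),
\quad n=k,\ k+1.
\end{equation}
Hence the finite number $S_\ep=\sup|\f(x)|/(|x|^{-k-1}+\ep|x|^{-k})$
satisfies
\[
S_\ep\leq C\|\one_{|z|>R}V\|_\Kg S_\ep+CR^{k+1}\|V\|_\Kg\|\f\|_\infty .
\]
Taking $R$ large and $\ep\to0$ gives $\f\in\Ng_k$. By \eqref{multi} again,
the region $|z|>R$ contributes $O(\|\one_{|z|>R}V\|_\Kg)$ to
$|x|^{k+1}\f(x)$, and therefore
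\[
-4\pi|x|^{k+1}\f(x)=\int|z|^kP_k(\hat x\cdot\hat z)(V\f)(z)dz+o(1),
\quad|x|\to\infty.
\]
By the addition theorem, the integral vanishes for all $\hat x$ if and
only if all harmonic moments of degree $k$ vanish. The lemma follows by
induction on $k$.
\end{proof}

\section{The regular case and reduction to low energies}

\begin{proposition}\label{high}
For every $\mu_0>0$, $W(1-\theta_{\mu_0}(|\nabla|))$ is bounded in $L^p$
for all $1\leq p\leq\infty$. If $\Ng=\{0\}$, then so is $W$.
\end{proposition}

To prove both statements at once, let $\beta=0$ if $\Ng=\{0\}$ and
$\beta=\theta_{\mu_0/2}$ otherwise, and put $V^\lam=V-\beta(\lam)U$.
This potential is real, and $1+V^\lam G_0(\lam)$ is invertible in $L^1$
for every $\lam\in\R$, including $\lam=0$.

\subsection{Estimates in the Kato norm}

Define for $y\in\R^3$
\[
m_y^\pm(\lam)=(1+V^\lam G_0(\lam))^{-1}V^\lam G_0(\pm\lam)\delta_y,\quad
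n_y^\pm(\lam)=G_0(\pm\lam)\delta_y-G_0(\lam)m_y^\pm(\lam),
\]
so that $m_y^\pm=V^\lam n_y^\pm$. The following is a variant of estimates
in \cite{BG,BG2}.

\begin{lemma}\label{wiener}
$\|m_y^\pm\|_{L^1(\A)}+\|\partial_\lam m_y^\pm\|_{\Bg(\A)}\leq C$
uniformly in $y$.
\end{lemma}

\begin{proof}
Let $\Wg$ be the Banach algebra of families $a(\lam)1+K(\lam)$, where
$K(\lam)$ is an integral operator, with the norm
$\|a\|_\A+\sup_w\int\|K(\cdot\,;z,w)\|_\A dz$. Its elements act in
$L^1(\A)$ and their transposes in $L^\infty(\A)$. We have
$\|VG_0\|_\Wg=\|V\|_\Kg/4\pi$. We show that $1+K$,
$K=V^\lam G_0(\lam)$, is invertible in $\Wg$. By a partition of unity it
suffices to find elements of $\Wg$ which agree with the inverse near a
given $\lam_0\in\R$, and near infinity.

The constant $(1+K(\lam_0))^{-1}=1-(1+K(\lam_0))^{-1}K(\lam_0)$ belongs to
$\Wg$. Moreover $\theta_\delta(\lam-\lam_0)(K(\lam)-K(\lam_0))\to0$ in
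$\Wg$ as $\delta\to0$, by \eqref{loc} if $V\in C_0^\infty$ and by density
in general. So a Neumann series gives the inverse near $\lam_0$.

Near infinity we take $(1-K)(1-(1-\theta_N)K^2)^{-1}$, for which we need
$(1-\theta_N)(VG_0)^2\to0$ in $\Wg$ as $N\to\infty$. We may again suppose
$V\in C_0^\infty$. In prolate spheroidal coordinates, with the first axis
along $z-w$, the kernel $k(\lam;z,w)$ of $G_0VG_0$ satisfies
\[
\check k(t)=\frac{\one_{t>|z-w|}}{32\pi^2}\int_{\Sp}
V\Big(\frac{z+w}2+\frac12\big(t\w_1,\sqrt{t^2-|z-w|^2}\,\w'\big)\Big)d\w .
\]
Each coordinate of the argument is monotone in $t$. Thus $\check k$ has
bounded variation uniformly in $z,w$, and
$\|(1-\theta_N)k\|_\A\les N^{-1}$. This proves the invertibility and the
bound for $m=m_y^\pm$ in $L^1(\A)$.

Next let $\kappa=\lam+h$ and $n=n^\pm_y$. Then
$(1+K(\lam))(m(\lam)-m(\kappa))$ equals
\[
V^\lam\{(G_0(\pm\lam)-G_0(\pm\kappa))\delta_y
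-(G_0(\lam)-G_0(\kappa))m(\kappa)\}+(V^\lam-V^\kappa)n(\kappa).
\]
The kernel of $G_0(\lam)-G_0(\kappa)$ has norm at most $|h|/4\pi$ in $\A$.
The function $\|n(\cdot,z)\|_\A$ is dominated by the Newton potential of
a measure of bounded mass, so it is bounded in $L^2({\rm supp}\,U)$
uniformly in $y$. Hence \eqref{cons}, applied to $V^\lam$, gives
\[
|h|^{-1}\|m(\cdot+h,z)-m(\cdot,z)\|_\A
\les|V(z)|+|U(z)|(1+\|n(\cdot,z)\|_\A).
\]
By Fatou's lemma the same bound holds for $\int|t||\check m|(dt,z)$, and
the right side is bounded in $\Bg$.
\end{proof}

\subsection{Waves produced by localized sources}

For $F\in L^1(\A)$ and $0<\ep\leq\rho$ we define
\begin{align}
\Ig_\pm F(x)&=\int_0^\infty e^{-\ep\lam}[G_0(\pm\lam)F(\lam)](x)\lam\,d\lam
=-\iint\frac{\check F(dt,z)dz}{4\pi|x-z|(t\pm|x-z|+i\ep)^2},\label{defI}\\
\Rg_\pm F(x)&=\Ig_\pm F(x)+\int_{|x-z|>\rho}\frac{F(0,z)dz}{4\pi|x-z|^3},
\qquad[F]_\rho=\sup_{\ep\leq\rho,\ \pm}\|\Rg_\pm F\|_1.\label{defR}
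\end{align}
The added term removes the non-integrable tail of $\Ig_\pm F$, and will
cancel in the end. By Fubini's theorem, $[\,\cdot\,]_\rho$ obeys the
triangle inequality for sums and integrals which converge absolutely in
$L^1(\A)$. We write $\|\check F\|_q$ for the norm in $L^q(\R^4)$.

We need two $L^2$ estimates. The first is the usual local energy estimate.
The second comes from Yajima's formula for the first Born term
(\cite{Y95}, see also \cite{BS}).

\begin{lemma}\label{L2}
{\rm(1)} If $F(\lam,z)=0$ for $|z-c|>R$, then
$\|\Ig_\pm F\|_2\les R^{1/2}\|\check F\|_2$.

\noindent{\rm(2)} For compactly supported $f\in L^2$, the function
$\Theta_f(\xi)=\int\frac{e^{i|\xi||z|-i\xi z}}{4\pi|z|}f(z)dz$ satisfies
$\|\nabla\Theta_f\|_2\les\|f\|_2$.
\end{lemma}

\begin{proof}
(1) For $v\in C_0^\infty$ we have
$-i\lam G_0(\lam)v=\int_0^\infty e^{i\lam t}\cos(t|\nabla|)v\,dt$. By
Huygens' principle, $\cos(t|\nabla|)v$ on $|z-c|\leq R$ depends only on
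$v$ on $||x-c|-t|\leq R$. Plancherel's theorem gives
$\int_\R\|\lam G_0(\lam)v\|^2_{L^2(|z-c|\leq R)}d\lam\les R\|v\|_2^2$,
and (1) follows by duality.

(2) We may suppose $f\in C_0^\infty$. In the sense of distributions,
\[
(2\pi)^3\Theta_f(\xi)=\int\frac{\hat f(k)dk}{|k|^2-2k\xi-i0}
=i\int_{\Sp}\int_0^\infty e^{2ir\w\xi}L(r,\w)dr\,d\w,
\]
where $L(r,\w)=\int_0^\infty e^{-ir\sigma}\hat f(\sigma\w)\sigma d\sigma$.
Two applications of Plancherel's theorem give
$\|\nabla\Theta_f\|_2\les\|L\|_{L^2(drd\w)}\les\|f\|_2$.
\end{proof}

\begin{lemma}\label{source}
Let $\check F\in L^2(\R^4)$ vanish for $|z-c|>R$, where $R\leq\rho$.

\noindent{\rm(1)} If $\check F$ vanishes for $|t-t_0|>L$, where $L\geq R$,
then
\[
[F]_\rho\les(\rho R)^{1/4}L^{1/2}(L+|t_0|)\|\check F\|_2.
\]
{\rm(2)} If $D=|c-y|\geq4R$ and $\check F$ vanishes for $|t-|z-y||>d$,
where $d\leq R$, then
\[
[F]_\rho\les(\rho R)^{1/4}d^{1/2}D\|\check F\|_2.
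\]
\end{lemma}

\begin{proof}
Put $\tau=L+|t_0|$, $l=L$ in case (1) and $\tau=2D$, $l=d$ in case (2),
and let $X=(Rl)^{1/2}\tau\|\check F\|_2$. Then $R\leq\tau$, $|t|\leq\tau$
on the support of $\check F$, and
\begin{equation}\label{F1}
(\tau/R)\|\check F\|_1\les X .
\end{equation}
We have to show $[F]_\rho\les(\rho/R)^{1/4}X$. With $r=|x-z|$, the kernel
of $\Rg_\pm$ is $O(r^{-3})$ for $r>2\tau$ and $O((\tau+\rho)r^{-4})$ for
$r>2(\tau+\rho)$. Therefore $\Rg_\pm F$ on $|x-c|>3\tau$, and the added
term of \eqref{defR} on $|x-c|\leq3\tau$, have $L^1$ norms
\[
\les(1+|\log(\tau/\rho)|)\|\check F\|_1\les(\rho/R)^{1/4}X .
\]
It remains to show $\int_{|x-c|\leq3\tau}|\Ig_\pm F|dx\les X$. From now on
$|x-c|\leq3\tau$.

(1) The shell $||x-c|-|t_0||\leq4L$ has volume $\les L\tau^2$, and it
contributes $\les X$ by Lemma \ref{L2}(1). Outside it we have
$|t\pm r|\geq2L$ and $r\leq4\tau$. So the integral over this region of the
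modulus of the kernel in \eqref{defI} is $\les\tau/L$, and \eqref{F1}
applies.

(2) Let $y=0$. As $t\geq D/2$ on the support, \eqref{defI} bounds the
integral of $|\Ig_+F|$ by $C\|\check F\|_1$. It thus suffices to estimate,
in each region, either $\Ig_-F$ or $w=(\Ig_+F-\Ig_-F)/\pi i$. We have
\[
\hat w(\xi)=e^{-\ep|\xi|}\Theta(\xi),\quad
\Theta(\xi)=\iint e^{i|\xi|t-i\xi z}\check F(t,z)dtdz
=\int_{-d}^de^{is|\xi|}\Theta_{f_s}(\xi)ds,
\]
where $f_s(z)=4\pi|z|\check F(s+|z|,z)$. When $\nabla_\xi$ falls on
$\Theta_{f_s}$ we use Lemma \ref{L2}(2). When it falls on $e^{is|\xi|}$ we
obtain $i\xi/|\xi|$ times the function $\Theta$ which belongs to
$(t-|z|)\check F$, and we use Lemma \ref{L2}(1) with $\ep\to0$. Thus
$\|\nabla\Theta\|_2\les(d^{1/2}D+dR^{1/2})\|\check F\|_2$. Since
$\ep e^{-\ep|\xi|}\leq|\xi|^{-1}$, Hardy's inequality gives the first of
the estimates
\begin{equation}\label{two}
\||x|w\|_2\les d^{1/2}D\|\check F\|_2,\qquad
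\|w\|_2\les R^{1/2}\|\check F\|_2 .
\end{equation}
The second is Lemma \ref{L2}(1). Let $\sigma=|x|-2\hat x\cdot c$, so that
$|x|\sigma=|x-c|^2-D^2$, and let
\[
\Sigma_1=\{|\sigma|\leq4R\},\qquad\Sigma_2=\{|x||\sigma|\leq32dD\}.
\]
Then $\int_{\Sigma_1}|x|^{-2}dx\les R$ and $|\Sigma_2|\les dD^2$, and
\eqref{two} implies $\int_{\Sigma_1\cup\Sigma_2}|w|dx\les X$. Outside
$\Sigma_1\cup\Sigma_2$ we have
\[
\big||x-z|-|z|\big|=\frac{|x|\,\big||x|-2\hat x\cdot z\big|}{|x-z|+|z|}
\geq\frac{|x||\sigma|}{16D}\geq2d,
\]
hence $|t-r|\geq|x||\sigma|/32D$. There the kernel of $\Ig_-$ is
$O(D|x|^{-2}\sigma^{-2})$ if $r\geq D/4$, and $O(D^{-2}r^{-1})$ if
$r<D/4$. Its integral with respect to $x$ is $\les D/R$, and \eqref{F1}
finishes the proof.
\end{proof}

\subsection{Single and double scattering}

\begin{lemma}\label{double}
Let $f_1,f_2\in L^2$ have supports of diameters at most $R_1$ and
$R_2$, where $R_2\leq\rho$. Then, for $y\in\R^3$ and $s\in\R$,
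\begin{gather}
[f_2G_0(\pm\lam)\delta_y]_\rho\les(\rho R_2)^{1/4}\|f_2\|_2,\label{s1}\\
[e^{i\lam s}f_2G_0(\lam)f_1G_0(\pm\lam)\delta_y]_\rho
\les(\rho R_2)^{1/4}R_1^{1/2}\|f_2\|_2
\Big\|\Big(1+\frac{|s|}{|\cdot-y|}\Big)f_1\Big\|_2.\label{s2}
\end{gather}
\end{lemma}

\begin{proof}
(1) We first separate the supports from $y$ and from each other. Cut $f_j$
by fine Whitney cubes of $\R^3\setminus\{y\}$. There are $O(1)$ cubes of
each dyadic diameter $a$, and only $O(1)$ values $a\geq R_j$ occur. The
pieces have diameters at most $\min(a,R_j)$, so the right sides of
\eqref{s1} and \eqref{s2} for the pieces add up to at most a constant
times the original ones.

Next cut $f_2(z)f_1(w)$ by a Whitney decomposition of $\{z\neq w\}$ into
products of two cubes of equal diameter $a$, whose distance is comparable
to a large multiple of $a$. Each cube occurs in $O(1)$ products. By
Schwarz's inequality, the sum of the right sides of \eqref{s2} over the
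products of size $a$ is at most the original one times
$C\min(1,a/R_2)^{1/4}\min(1,a/R_1)^{1/2}$. This is summable, since only
$O(1)$ values $a\geq\max(R_1,R_2)$ occur.

Hence, choosing $c_j\in{\rm supp}f_j$ and putting $d_j=|c_j-y|$,
$d_0=|c_1-c_2|$, we may assume
\[
10R_j\leq\min(d_0,d_j),\quad\|f_j\|_2=1,\quad j=1,2 .
\]

(2) We prove \eqref{s1}. As $\overline{\Rg_\pm F}=\Rg_\mp\overline F$, we
need only consider $F=f_2G_0(\lam)\delta_y$. For
$F_d=(\lam d)^{-1}\sin(\lam d)F$, the function $\check F_d$ is supported
in $|t-|z-y||\leq d$ and $\|\check F_d\|_2\les d^{-1/2}d_2^{-1}$. Apply
Lemma \ref{source}(2), let $d\to0$ and use Fatou's lemma.

(3) Let $F$ be the function on the left of \eqref{s2} and
$b=(\rho R_2)^{1/4}R_1^{1/2}$. We have to prove
\begin{equation}\label{goal}
[F]_\rho\les b\,(1+|s|/d_1).
\end{equation}
Fix $z\in{\rm supp}f_2$ and use for $w$ the coordinates $r_0=|z-w|$,
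$r_1=|w-y|$ and the angle $\varphi$ around the line through $z$ and $y$.
Then $\check F(t,z)=(4\pi)^{-2}f_2(z)k(t-s,z)$, where $k(\cdot,z)$ is the
image under $w\mapsto r_0\pm r_1$ of the measure $f_1d\nu$, and
\[
d\nu=\frac{dw}{r_0r_1}=\frac{dr_0\,dr_1\,d\varphi}{|z-y|}
\quad\mbox{on }{\rm supp}f_1 .
\]
Since $r_1$ varies in an interval of length $R_1$, the image of $\nu$ has
density at most $\Lambda=2\pi R_1/|z-y|$. For the sign $+$ we may also
take $\Lambda=2\pi$, because $|r_0-r_1|\leq|z-y|$. Schwarz's inequality
gives $\|k(\cdot,z)\|_2^2\leq\Lambda\int|f_1|^2d\nu\les\Lambda/d_0d_1$.
Let $d$ and $D$ be the smallest and the largest of $d_0,d_1,d_2$. The
middle one is at least $D/2$, so
\begin{equation}\label{Fl2}
\|\check F\|_2\les R_1^{1/2}(d_0d_1d_2)^{-1/2}\les R_1^{1/2}d^{-1/2}D^{-1}.
\end{equation}
Lemma \ref{source}(1) applies with $t_0=s+d_0\pm d_1$ and $L=2R_1+R_2$,
and gives
\begin{equation}\label{first}
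[F]_\rho\les b\,(L/d)^{1/2}(1+|s|/D).
\end{equation}
This proves \eqref{goal} when $R_1,R_2\leq d$.

(4) Suppose $R_1>d$. Then $d=d_2>R_2$ and $L\leq3R_1$. For the sign $-$ we
have $|t-s|\leq|z-y|\leq2d$ on the support, and we may take $t_0=s$,
$L=2d$ in the derivation of \eqref{first}. For the sign $+$ we use
$\Lambda=2\pi$, which gives $\|\check F\|_2\les D^{-1}$ in place of
\eqref{Fl2}. In both cases Lemma \ref{source}(1) yields \eqref{goal}.

(5) Suppose $R_2>d$. Then $d=d_1>R_1$ and $L\leq3R_2$. If
$|s|+3d\geq R_2$, then \eqref{first} suffices, since
\[
(L/d)^{1/2}(1+|s|/D)\les(R_2/d)(1+|s|/R_2)\les1+|s|/d .
\]
Otherwise $|t-|z-y||\leq|s|+3d\leq R_2$ on the support. Lemma
\ref{source}(2) and \eqref{Fl2} then give $[F]_\rho\les b(1+|s|/d)^{1/2}$.
\end{proof}

\paragraph{Completion of the proof of Proposition \ref{high}.}
Write $V=\sum v_j$ as in the definition of $\Bg$, with
$b_j=\rho_j^{1/2}\|v_j\|_2$ summable, and put
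\[
F^\pm_{j,y}(\lam)=v_j\{G_0(\pm\lam)\delta_y-G_0(\lam)VG_0(\pm\lam)\delta_y
+G_0(\lam)VG_0(\lam)m_y^\pm(\lam)\}.
\]
This equals $v_jn_y^\pm(\lam)$ whenever $\beta(\lam)=0$. We claim that
\begin{equation}\label{key}
\sup_y\,[F^\pm_{j,y}]_{\rho_j}\les b_j .
\end{equation}
For the first two terms this is Lemma \ref{double} with $s=0$. In the third
we write
$G_0(\lam)m_y^\pm(\lam)=\iint e^{i\lam s}G_0(\lam)\delta_{z}\,\check m_y^\pm(ds,z)dz$.
By \eqref{s2} its contribution is
\[
\les b_j\sum_i\rho_i^{1/2}\int\Big(\|v_i\|_2\|m_y^\pm(\cdot,z)\|_\A
+\Big\|\frac{v_i}{|\cdot-z|}\Big\|_2
\|\partial_\lam m_y^\pm(\cdot,z)\|_\A\Big)dz .
\]
Schwarz's inequality, applied to each block of $g\in\Bg$, shows that
\[
\int\big\||\cdot-z|^{-1}v\big\|_2\,|g(z)|dz\les\|v\|_2\|g\|_\Bg .
\]
So Lemma \ref{wiener} proves \eqref{key}.

Let $u$ be a Schwartz function such that $\beta(|\nabla|)u=0$. By
\eqref{stat}, $u-Wu=\sum_jY_ju$, where
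\[
Y_ju=\lim_{\ep\to0}\int_0^\infty e^{-\ep\lam}G_0v_j(1+G_0V)^{-1}E_0u\,d\lam
=\lim_{\ep\to0}\frac1{\pi i}\int\Ig_+(F^+_{j,y}-F^-_{j,y})u(y)dy,
\]
and the sum and the limit converge in $L^\infty$. Since
$F^+_{j,y}(0)=F^-_{j,y}(0)$, we may replace $\Ig_+$ by $\Rg_+$ with
$\rho=\rho_j$. Then \eqref{key} gives $\|Y_ju\|_1\les b_j\|u\|_1$, and so
$\|Wu\|_1\les\|u\|_1$. On the other hand, transposition in \eqref{stat}
gives
\[
(u-Wu)(x)=\int_0^\infty\la m_x^+,E_0u\ra d\lam
=\sum_j\lim_{\ep\to0}\frac1{\pi i}\la(\Ig_+-\Ig_-)F^+_{j,x},u\ra .
\]
As $\Ig_+-\Ig_-=\Rg_+-\Rg_-$, \eqref{key} implies
$\|Wu\|_\infty\les\|u\|_\infty$. We apply these bounds to
$(1-\theta_{\mu_0}(|\nabla|))u$, or to all Schwartz functions $u$ if
$\beta=0$, and interpolate. \qed

\section{Low energy behavior of the resolvent}

By Proposition \ref{high} and duality, $W_1$ and $W_1^\ast=W_1^{-1}$ are
bounded in all $L^p$. It remains to study $W\theta_{\mu_0}(|\nabla|)$ for
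small $\mu_0$ when $\Ng\neq\{0\}$. We regard $H$ as the perturbation of
$H_1$ by $U$.

\subsection{Dyadic estimates}

Let $\chi_\mu=\theta_\mu-\theta_{\mu/2}$ on $(0,\infty)$. For a function
$a$ on $[\mu/2,2\mu]$ let $\|a\|_\mu$ be the infimum of
$\|\tilde a\|_\A+\mu\|\tilde a'\|_\A$ over its extensions $\tilde a$ to
$\R$. This is a Banach algebra norm, and $\|\lam^k\|_\mu\les\mu^k$ for
integers $k$. We have
\begin{gather}
\|a-a(0)\|_\mu\les\mu\|a'\|_\A,\qquad
\|a\|_\mu\les\|a\|_\A+\|\lam a'\|_\A,\label{amu}\\
\|(\chi_\mu a)(|\nabla|)u\|_\infty\les\mu^{3/p}\|a\|_\mu\|u\|_p,
\quad1\leq p\leq\infty.\label{radial}
\end{gather}
Indeed, the first bound follows from $\|e^{i\lam t}-1\|_\mu\les\mu|t|$,
and the second by cutting $a$ off to $\lam\sim\mu$. For \eqref{radial} we
may take $\mu=1$ and $a=e^{i\lam t}$. The convolution kernel is then
$O(\ax^{-1}\la|x|-|t|\ra^{-3})$, so it is bounded and has $L^1$ norm
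$\les1+|t|$.

We write $\|f\|_{X,\mu}$ for the norm in $X$ of
$x\mapsto\|f(\cdot,x)\|_\mu$, and $Q(\lam)=G_1(\lam)-G_1(0)$.

\begin{lemma}\label{dyadic}
Uniformly in $\mu>0$ and $1\leq p\leq\infty$,
\begin{gather}
|G_1(0;x,y)|\les|x-y|^{-1},\quad\|\partial_\lam G_1(\cdot\,;x,y)\|_\A\les1,
\quad\|Q(\cdot\,;x,y)\|_\mu\les\mu,\label{e1}\\
\|E_1u\|_{L^\infty,\mu}\les\mu^2\|u\|_1,\qquad
\Big\|\int\chi_\mu G_1f\,d\lam\Big\|_1\les\mu^{-1}\|f\|_{L^1,\mu},\label{e2}\\
\Big|\int\chi_\mu\la f,E_1u\ra d\lam\Big|
\les\mu^{3/p}\|f\|_{L^1,\mu}\|u\|_p.\label{e3}
\end{gather}
\end{lemma}

\begin{proof}
Let $n^\pm=\sum_{j\geq0}[(-G_0(\lam)V_1)^jG_0(\pm\lam)\delta_y](x)$. The
inequality $|x-y|\leq|x-z|+|z-y|$ shows that the $j$-th term has norm at
most $(2\pi)^{-j}|x-y|^{-1}$ in $\A$. Differentiation in $\lam$ removes one
of the $j+1$ denominators, so that, as in \cite{RS}, the derivative has
norm at most $(j+1)(4\pi)^{-j}$. The kernels of $G_1$ and $E_1$ are $n^+$
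and $\lam(n^+-n^-)/\pi i$, and $n^+=n^-$ at $\lam=0$. Hence \eqref{amu}
gives \eqref{e1} and the first part of \eqref{e2}.

The Born series also represents $G_1(\lam)\delta_z$ as a superposition of
the functions $e^{i\lam s}G_0(\lam)\delta_w$, $s\geq0$, with total mass at
most $2$. For $a=\chi_\mu f(\cdot,z)$,
\[
\Big\|\int a(\lam)e^{i\lam s}G_0(\lam)\delta_w\,d\lam\Big\|_1
=2\pi\int_0^\infty r|\check a(-r-s)|dr\les\|a'\|_\A
\les\mu^{-1}\|f(\cdot,z)\|_\mu,
\]
which proves the second part. Finally
$\int aE_1u\,d\lam=W_1a(|\nabla|)u$ is a continuous function. We estimate
its value at $z$ by \eqref{radial} and the boundedness of $W_1$ in
$L^\infty$, and integrate over $z$. This gives \eqref{e3}.
\end{proof}

For a family of operators $X(\lam)$ we put
\[
Z_\mu[X]u=\int_0^\infty\chi_\mu(\lam)X(\lam)E_1(\lam)u\,d\lam,\qquad
Z[X]=\sum_{\mu=\mu_0,\,\mu_0/2,\dots}Z_\mu[X].
\]
Let $f$, $g$ and the scalar $b$ depend on $\lam$, and let $\varphi$ be
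independent of $\lam$. Lemma \ref{dyadic} immediately gives
\begin{align}
\|Z_\mu[bG_1f\otimes g]\|_{L^1\to L^1}
&\les\|b\|_\mu\,\mu\|f\|_{L^1,\mu}\|g\|_{L^1,\mu},\label{z1}\\
\|Z_\mu[bG_1f\otimes g]\|_{L^\infty\to L^\infty}
&\les\|b\|_\mu(\mu\|f\|_{L^1,\mu}+\|f\|_{\Kg,\mu})\|g\|_{L^1,\mu},\label{z2}\\
\|Z_\mu[b\varphi\otimes g]\|_{L^p\to L^p}
&\les\|b\|_\mu\,\mu^{3/p}\|\varphi\|_p\|g\|_{L^1,\mu}.\label{z3}
\end{align}
Below $\Og(\mu^k)$ denotes a quantity whose norm is at most
$C\mu^k|\log\mu|^C$. Functions of $\lam$ are always measured by
$\|\cdot\|_\mu$ or $\|\cdot\|_{X,\mu}$.

\subsection{Separation of the singular part}

The space $\Ng$ is finite dimensional and $\dim\Ng/\Eg\leq1$. Let $\f_j$,
$j\geq1$, be a real orthonormal basis of $\Eg$, and let $\f_0$ be a real
resonance. The index $0$ is omitted if $\Ng=\Eg$. Put $g_j=-U\f_j$, so that
$H_1\f_j=g_j$ and $G_1(0)g_j=\f_j$. Choose real $e_j\in C_0^\infty$ with
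$\la e_j,\f_k\ra=\delta_{jk}$, and a ball $B$ containing the supports of
$U$ and of all $e_j$. Let $\tilde U=U+\sum e_j\otimes e_j$.

The operator $1+\tilde UG_1(0)$ is injective in $L^2(B)$. Indeed, let
$f=-\tilde Uw$ with $w=G_1(0)f$. Then
$\la f,\f_k\ra=\la w,g_k\ra=-\la Uw,\f_k\ra$, so $\la e_k,w\ra=0$ for all
$k$. It follows that $w=-G_1(0)Uw$, that is $w\in\Ng$, and hence $w=0$ and
$f=0$. The inverse is therefore $1$ plus a Hilbert--Schmidt operator, and
is bounded for $\|\cdot\|_{L^2(B),\mu}$. By \eqref{e1} and a Neumann
series, $(1+\tilde UG_1(\lam))^{-1}$ exists for small $\mu$ and differs
from its value at $\lam=0$ by $\Og(\mu)$ as an operator for this norm.
Define
\[
\Gamma=(1+\tilde UG_1)^{-1}\tilde U,\quad h_j=(1+\tilde UG_1)^{-1}e_j,\quad
M_{jk}=\la e_j,G_1h_k\ra-\delta_{jk}.
\]
Both $\Gamma$ and $M$ are symmetric. From $e_j=g_j+\tilde UG_1(0)g_j$ and
$\tilde UG_1h_j=e_j-h_j$ we obtain
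\begin{equation}\label{hM}
h_j=g_j+r_j,\quad r_j=-\Gamma Qg_j,\qquad M_{jk}=\la h_j,Qg_k\ra .
\end{equation}
If $w=(1+G_1U)^{-1}v$, then
$(1+G_1\tilde U)w=v+\sum\la e_j,w\ra G_1e_j$, and so
\begin{equation}\label{fesh}
w=v-G_1\Gamma v+\sum_j\la e_j,w\ra G_1h_j,\qquad
\sum_kM_{jk}\la e_k,w\ra=-\la h_j,v\ra .
\end{equation}
We show in Lemma \ref{matrix} that $N=M^{-1}$ exists for small $\lam>0$.
Since $(1+G_0V)^{-1}E_0=(1+G_1U)^{-1}E_1$, we then have for small $\mu_0$
\begin{equation}\label{split}
W\theta_{\mu_0}(|\nabla|)=W_1\theta_{\mu_0}(|\nabla|)-Z[G_1\Gamma]
-\sum_{j,k}Z_{jk},\quad Z_{jk}=Z[N_{jk}G_1h_j\otimes h_k].
\end{equation}

\begin{lemma}\label{regular}
$Z[G_1\Gamma]$ is bounded in $L^p$ for all $1\leq p\leq\infty$.
\end{lemma}

\begin{proof}
By \eqref{e2}, $Z_\mu[G_1\Gamma]=\Og(\mu)$ as an operator in $L^1$. Next,
$(G_1\Gamma E_1u)(x)=\la\Gamma G_1\delta_x,E_1u\ra$ and
$\Gamma G_1\delta_x=f_x+\Og(\mu)$ in $L^2(B)$, where
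$f_x=\Gamma(0)G_1(0)\delta_x$ is bounded in $L^2(B)$, uniformly in $x$.
The remainders are summable by \eqref{e3}, and $f_x$ contributes
$\la f_x,W_1\theta_{\mu_0}(|\nabla|)u\ra=O(\|u\|_\infty)$. The lemma
follows by interpolation.
\end{proof}

\subsection{Truncated zero energy states}

Let $\ell_0=0$. For $j\geq1$ let $\ell_j=2$ if $\Ng=\Ng_2$ and $\ell_j=1$
otherwise, so that $\f_j\in\Ng_{\ell_j}$. With $\zeta(x)=\theta(\mu|x|)$,
which equals $1$ on $B$ for small $\mu$, put
\[
\f_j^\mu=\zeta\f_j,\qquad
q_j=g_j-(H_1-\lam^2)\f_j^\mu=\lam^2\f_j^\mu+[\Delta,\zeta]\f_j .
\]
As $\f_j^\mu$ has compact support, we have
$G_1(H_1-\lam^2)\f_j^\mu=\f_j^\mu$ and
$\la(H_1-\lam^2)\f_j^\mu,E_1u\ra=0$. Hence
\begin{equation}\label{quasi}
G_1g_j=\f_j^\mu+G_1q_j,\quad\la g_j,E_1u\ra=\la q_j,E_1u\ra,\quad
Qg_j=G_1q_j\ \mbox{on }B .
\end{equation}
These identities supply all the cancellation we need. Since
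$\int_{|x|\leq4/\mu}|V|dx\les\mu^{-1}$, Caccioppoli's inequality gives
$\int_{1\leq\mu|x|\leq2}|\nabla\f_j|^2dx\les\mu^{1+2\ell_j}$. Thus
$\|[\Delta,\zeta]\f_j\|_2\les\mu^{3/2+\ell_j}$, and
\begin{equation}\label{comm}
\|[\Delta,\zeta]\f_j\|_1\les\mu^{\ell_j},\qquad
\|[\Delta,\zeta]\f_j\|_\Kg\les\mu^{1+\ell_j}.
\end{equation}
Using also $|\f_j|\les\ax^{-1-\ell_j}$, \eqref{e1} and \eqref{hM}, we get
\begin{equation}\label{qr}
\begin{gathered}
\|q_j\|_{L^1,\mu}=\Og(\mu^{\ell_j}),\\
\|q_j\|_{\Kg,\mu}+\|G_1q_j\|_{L^\infty,\mu}+\|r_j\|_{L^2(B),\mu}
=\Og(\mu^{\min(1+\ell_j,2)}).
\end{gathered}
\end{equation}
By \eqref{quasi} we may replace $G_1h_j\otimes h_k$ inside $Z_\mu$ by
$(\f_j^\mu+G_1(q_j+r_j))\otimes(q_k+r_k)$. Then \eqref{z1}--\eqref{z3} and
\eqref{qr} give, for $1\leq p\leq\infty$,
\begin{equation}\label{basic}
\|Z_\mu[bG_1h_j\otimes h_k]\|_{L^p\to L^p}
\leq\|b\|_\mu\,\Og(\mu^{\min(3/p,\,1+\ell_j,\,2)+\ell_k}).
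\end{equation}

\begin{lemma}\label{matrix}
For small $\mu$ we have $M=O(\mu)$, and $M$ is invertible. There is
$a\in\A$ with $\lam a'\in\A$ and $a(0)\neq0$ such that, for $j,k\geq1$,
\[
N_{00}=\lam^{-1}a(\lam)+\Og(1),\quad N_{0k}=N_{k0}=\Og(\mu^{-1}),\quad
N_{jk}=\lam^{-2}\delta_{jk}+\Og(\mu^{-1}).
\]
\end{lemma}

\begin{proof}
Let $j,k\geq1$. Since $\la\f_j^\mu,\f_k^\mu\ra=\delta_{jk}+O(\mu)$,
\eqref{hM} and \eqref{quasi}--\eqref{qr} give
\[
M_{jk}=\la\f_j^\mu,q_k\ra+\la G_1q_j,q_k\ra+\la r_j,G_1q_k\ra
=\lam^2\delta_{jk}+\Og(\mu^3).
\]
Likewise $M_{0k}=\la h_0,G_1q_k\ra=\Og(\mu^2)$ and
$M_{00}=\lam\gamma(\lam)+\Og(\mu^2)$, where
\[
\gamma(\lam)=\lam^{-1}\la g_0,Q(\lam)g_0\ra
=\int_0^1\la g_0,G_1'(\tau\lam)g_0\ra d\tau .
\]
By \eqref{e1}, $\gamma$ and $\lam\gamma'$ belong to $\A$. We have
$G_1'=(1+G_0V_1)^{-1}G_0'(1+V_1G_0)^{-1}$ and
\begin{equation}\label{g0}
(1+V_1G_0(0))^{-1}g_0=-V\f_0 .
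\end{equation}
Hence $\gamma(0)=i\la V,\f_0\ra^2/4\pi\neq0$. By \eqref{loc}, for small
$\delta$ the function
$a=\{\gamma(0)+\theta_\delta(\gamma-\gamma(0))\}^{-1}$ has the stated
properties and equals $1/\gamma$ near $0$. The Schur complement of the
block $(M_{jk})_{j,k\geq1}$ is $\lam\gamma+\Og(\mu^2)$, and block
inversion gives the result.
\end{proof}

\section{Contribution of eigenfunctions}

Let $P$ be the orthogonal projection onto $\Eg$. That the obstruction for
large $p$ is of finite rank was observed for rapidly decaying $V$ in
\cite{Ydoc,CMY}. In our setting it takes the following form.

\begin{proposition}\label{eigen}
{\rm(1)} If $(j,k)\neq(0,0)$, then $Z_{jk}$ is bounded in $L^p$ for
$1\leq p<3$.

\noindent{\rm(2)} If $\Ng=\Eg$, then $W+PW_1$ is bounded in $L^p$ for
$2\leq p<\infty$. If $\Ng=\Ng_2$, it is bounded also in $L^\infty$.
\end{proposition}

\begin{proof}
(1) By \eqref{basic} and Lemma \ref{matrix}, the dyadic pieces of $Z_{jk}$
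are $\Og(\mu^{\min(3/p-1,1)})$ if $j\geq1$, and $\Og(\mu)$ if $j=0$,
$k\geq1$. These bounds are summable.

(2) Let $p\geq2$ and let $\ell\in\{1,2\}$ be the common value of the
$\ell_j$. In $Z_\mu[N_{jk}G_1h_j\otimes h_k]$ we successively replace
$G_1h_j$ by $\f_j^\mu$, then $\f_j^\mu$ by $\f_j$, then $N_{jk}$ by
$\lam^{-2}\delta_{jk}$. We use \eqref{z1}--\eqref{z3} with
$g=q_k+r_k=\Og(\mu^\ell)$, and $\|\f_j-\f_j^\mu\|_p\les\mu^{2-3/p}$. The
three errors are then $\Og(\mu^\ell)$, $\Og(\mu^\ell)$ and
$\Og(\mu^{3/p+\ell-1})$, which are summable in the stated cases. What
remains is
\[
\sum_jZ[\lam^{-2}\f_j\otimes g_j]+\sum_jZ[\lam^{-2}\f_j\otimes r_j].
\]
The dyadic pieces of the second sum are $\Og(\mu^{3/p})$, which suffices
for $p<\infty$. If $\ell=2$, then \eqref{comm} gives
$\|\lam^{-2}q_j-\f_j\|_{\Kg,\mu}\les\mu$. Hence, by \eqref{e1} and
\eqref{qr},
\[
\lam^{-2}r_j=-\lam^{-2}\Gamma G_1q_j=-\Gamma(0)G_1(0)\f_j+\Og(\mu)
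\quad\mbox{in }L^2(B).
\]
The remainders are summable in $L^\infty$. The constant term contributes
$-\la\Gamma(0)G_1(0)\f_j,W_1\theta_{\mu_0}(|\nabla|)u\ra\f_j$, which is
bounded in $L^\infty$.

Since $g_j=H_1\f_j$, the intertwining property shows that the first sum
is $PW_1\theta_{\mu_0}(|\nabla|)$. It also shows that
\[
PW_1(1-\theta_{\mu_0}(|\nabla|))
=\sum_j(\f_j\otimes g_j)W_1|\nabla|^{-2}(1-\theta_{\mu_0}(|\nabla|)),
\]
which is bounded in $L^p$ for $2\leq p\leq\infty$. Now (2) follows from
\eqref{split}, Lemma \ref{regular} and Proposition \ref{high}.
\end{proof}

\paragraph{Proof of Theorem \ref{main} (2)--(4).}
Let $\Ng=\Eg$. By Propositions \ref{high} and \ref{eigen}(1), Lemma
\ref{regular} and \eqref{split}, $W$ is bounded in $L^p$ for $1\leq p<3$.
The operator $W_1$ is invertible in every $L^p$. So, for the exponents in
Proposition \ref{eigen}(2), $W$ is bounded in $L^p$ if and only if $P$ is,
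that is, if and only if $\Eg\subset L^{p'}$. By Lemma \ref{decay} this
means $p<3$ in case (2) and $p<\infty$ in case (3), and it always holds in
case (4). In case (2), $p=\infty$ is excluded by interpolation. \qed

\section{Contribution of resonances}

Let $\Ng\neq\Eg$. All terms of \eqref{split} other than $Z_{00}$ are
bounded in $L^p$ for $1\leq p<3$. The following proposition therefore
completes the proof of Theorem \ref{main}.

\begin{proposition}
$Z_{00}$ is bounded in $L^p$ for $1<p<3$ and unbounded in $L^1$. The
operator $W$ is unbounded in $L^p$ for $3\leq p\leq\infty$.
\end{proposition}

\begin{proof}
(1) Let $Z_r=Z[\lam^{-1}aG_1g_0\otimes g_0]$. The difference
$Z_{00}-Z_r$ is produced by
\[
(N_{00}-\lam^{-1}a)G_1h_0\otimes h_0+\lam^{-1}aG_1r_0\otimes h_0
+\lam^{-1}a(\f_0^\mu+G_1q_0)\otimes r_0 .
\]
For $1\leq p<3$ the dyadic pieces are respectively $\Og(\mu)$ by
\eqref{basic}, $\Og(\mu^{1/p})$ by interpolation between \eqref{z1} and
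\eqref{z2}, and $\Og(\mu)$ by \eqref{z1}--\eqref{z3}. Thus we may replace
$Z_{00}$ by $Z_r$.

Let $J$ be the convolution with $g=W_1^\ast g_0\in L^1\cap L^2$. Then
$\la g_0,E_1u\ra=(E_0J^\ast u)(0)$. For $b\in C_0^1((0,\infty))$, the
operator $\int bG_1d\lam$ is a bounded function of $H_1$, so that
$\int bG_1g_0\,d\lam=W_1\int bG_0g\,d\lam$. Consequently
\begin{equation}\label{fact}
Z_r=W_1JT\,(a\theta_{\mu_0})(|\nabla|)J^\ast,
\end{equation}
where
\[
Tu(x)=\int_0^\infty\frac{e^{i\lam|x|}}{4\pi|x|}(E_0(\lam)u)(0)\frac{d\lam}\lam
=\frac1{8\pi^3|x|}\int\frac{u(y)dy}{|y|^2-|x|^2-i0}.
\]

(2) We estimate $T$ as Yajima does in \cite{Y16}. In the variables
$\tau=|x|^2$ and $\sigma=|y|^2$, the function $|x|Tu(x)$ is a multiple of
the boundary value of the Cauchy integral of
$\sigma^{1/2}\int_{\Sp}u(\sqrt\sigma\w)d\w$. For $1<p<3$,
$|\tau|^{(1-p)/2}$ is an $A_p$ weight, and the weighted inequality for the
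Hilbert transform (\cite{Gr}) gives $\|Tu\|_p\les\|u\|_p$.

Since $(\lam a)'\in\A$, we have $a(\lam)=\int e(t\lam)\nu(dt)$ with a
finite measure $\nu$ and $e(\lam)=(e^{i\lam}-1)/i\lam$. For $\mu\leq1$ we
have $\|e-1\|_\mu\les\mu$. For $\mu\geq1$ we have $\|e\|_\mu\les1$ and
$|\chi_\mu e|\les\mu^{-1}$. By \eqref{radial}, interpolation with $L^2$
and duality, $e(\pm|\nabla|)$ is bounded in $L^p$ for $1<p<\infty$. By
scaling, so is $a(|\nabla|)$. Hence $Z_r$ is bounded for $1<p<3$.

(3) By \eqref{stat} for $H_1$ and \eqref{g0},
\begin{equation}\label{lim}
\overline{\hat g(\eta)}=\la g_0,\psi_1(\cdot,\eta)\ra
\to-\la V,\f_0\ra\neq0,\quad\eta\to0 .
\end{equation}
Suppose that $Z_r$, and hence $W_1^\ast Z_r$, is bounded in $L^1$. The
operator $T$ commutes with dilations. Conjugating $W_1^\ast Z_r$ by
dilations, we obtain from \eqref{fact} a family which is uniformly bounded
in $L^1$ and converges strongly in $L^2$ to $a(0)|\hat g(0)|^2T$. By
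Fatou's lemma $T$ is bounded in $L^1$. This is false, because
$|x|^3Tu(x)\to-(8\pi^3)^{-1}\int u\,dy$ as $|x|\to\infty$ for
$u\in C_0^\infty$.

(4) We apply \eqref{fesh} with $v=\psi_1(\cdot,\eta)$ and
$w=\psi(\cdot,\eta)$. By \eqref{lim},
\[
\sum_kM_{0k}(|\eta|)\la e_k,\psi(\cdot,\eta)\ra\to\la V,\f_0\ra\neq0,
\quad\eta\to0.
\]
As $M=O(|\eta|)$, we get $\sum_k|\widehat{W^\ast e_k}(\eta)|\geq c|\eta|^{-1}$
near $0$, and this sum is not in $L^3$. By the Hausdorff--Young inequality,
some $W^\ast e_k$ is not in $L^{3/2}$. So $W$ is unbounded in $L^3$ and,
by interpolation, in $L^p$ for every $p\geq3$.
\end{proof}

\section{Sharpness of the assumption}\label{examples}

We prove Theorem \ref{sharp}. The potentials in (1) and (2) are of short
range, so $W$ is complete and $H$ has neither singular continuous spectrum
nor positive eigenvalues (\cite{Ag}).

\paragraph{Proof of (1).}
Here $W$ is unitary, and $W$ and $W^\ast$ are bounded in $L^1$. Hence
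$u\mapsto\int W^\ast u\,dx$ is a non-zero bounded functional on $L^1$,
given by some $h\in L^\infty$. For $u\in C_0^\infty$ the Fourier transform
$|\xi|^2\widehat{W^\ast u}$ of $W^\ast Hu$ vanishes at $0$. Thus
$\Delta h=Vh$, and so $\Delta|h|^2\geq2V|h|^2$. The spherical mean $m(r)$
of $|h|^2$ therefore satisfies $r^2m'(r)\geq2\int_0^rs^2V(s)m(s)ds$. It is
bounded, non-decreasing and eventually positive, and
$m(\infty)\geq2\int_0^\infty sV(s)m(s)ds$. This proves (1). \qed

\paragraph{Proof of (2).}
Let $\f=\ax^{-3/p}\in L^2\setminus L^p$ and $V=\Delta\f/\f$. As $\f>0$, we
have $H\geq0$ and the kernel of $H$ is spanned by $\f$. Hence
$WW^\ast=1-\|\f\|_2^{-2}\f\otimes\f$, which is unbounded in $L^p$. So $W$
or $W^\ast$ is unbounded in $L^p$. \qed

\paragraph{Proof of (3).}
Fix non-negative $v\in C_0^\infty(\{|x|<1\})$ and
$\chi\in C_0^\infty((0,1/4))$, both of integral one. Let $u$ be the
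Schwartz function with $E_0(\lam)u=\chi(\lam)|x|^{-1}\sin\lam|x|$. Take a
real $V_\ast\in C_0^\infty$ with $\|V_\ast\|_\Kg<1$, and put
$V_R=V_\ast+\alpha v(\cdot-X)$, where $X=(R,0,0)$ and
$0<\alpha\leq\alpha_0$. Denote the wave operators by $W_\ast$ and $W_R$. If
$\alpha_0$ is small, then $\|V_R\|_\Kg<1$ for large $R$. We claim that
there are $\alpha_0,c>0$, independent of $V_\ast$, such that
\begin{equation}\label{hump}
W_Ru\to W_\ast u\ \mbox{locally uniformly},\quad
\liminf_{R\to\infty}\|W_Ru\|_1\geq\|W_\ast u\|_1+c\alpha .
\end{equation}

Let $w_R=(1+G_0V_R)^{-1}E_0u$, and define $w_\ast$ similarly. The Born
series gives $|w_R(x)|\les|x|^{-1}$. Hence
$f=\alpha v(\cdot-X)w_R=O(R^{-1})$ and
\begin{equation}\label{wR}
w_R=w_\ast-(1+G_0V_\ast)^{-1}G_0f=w_\ast-G_0f+O(R^{-2}\ax^{-1}).
\end{equation}
This proves the first part of \eqref{hump}. It also shows that
$f(X+\cdot)=S(\lam)w_\ast(X+\cdot)+O(R^{-2})$, where
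$S(\lam)=(1+\alpha vG_0)^{-1}\alpha v=\alpha v+O(\alpha^2)$. For
$|z|\leq1$ we have, with a continuous compactly supported $b$ independent
of $R$,
\[
Rw_\ast(X+z)=-(2i)^{-1}\chi(\lam)e^{-i\lam(R+z_1)}
+b(\lam)e^{i\lam(R+z_1)}+O(R^{-1}).
\]
We evaluate \eqref{wR} on the half shell $x=X+(R+s)\w$, where $|s|\leq1$,
$\w\in\Sp$ and $\w_1>0$, and integrate over $\lam$. The term with $b$
carries the factor $e^{2i\lam R}$ and disappears by the Riemann--Lebesgue
lemma. Thus
\[
R^2(W_Ru-W_\ast u)(x)\to\frac1{8\pi i}\int\chi(\lam)e^{i\lam s}
\la e^{-i\lam\w z},S(\lam)e^{-i\lam z_1}\ra d\lam .
\]
Since $|\lam(s-\w z-z_1)|\leq3/4$, the limit has modulus at least a fixed
multiple of $\alpha$ when $\alpha_0$ is small. The half shell lies in
$|x|\geq R$ and has volume comparable to $R^2$, while $W_\ast u\in L^1$ by
Theorem \ref{main}. Fatou's lemma now gives \eqref{hump}.

Let $W^{(n)}$ be the wave operator for
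$\sum_{j\leq n}(\alpha_0/j)v(\cdot-X_j)$. By \eqref{hump} we can choose
inductively widely separated points $X_n$ and increasing balls $B_n$ such
that the Kato norms stay below $1$ and
\[
\|W^{(n)}u\|_{L^1(B_n)}\geq\frac{c\alpha_0}2\sum_{j\leq n}\frac1j,\qquad
\|W^{(n+1)}u-W^{(n)}u\|_{L^1(B_n)}\leq2^{-n}.
\]
The series $V=\sum_j(\alpha_0/j)v(\cdot-X_j)$ converges in $L^q$ for all
$q>1$, hence in $\Kg$. As $\|V\|_\Kg\leq1$, we have $\Ng=\{0\}$, and
$W^{(n)}u\to Wu$ uniformly by \eqref{stat}. Therefore
$\|Wu\|_{L^1(B_n)}\to\infty$, and $Wu\notin L^1$. \qed

\end{document}
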